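\documentclass[10pt]{amsart}

\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbf{CP}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Area}{\operatorname{Area}}

\begin{document}

\title[Non-holomorphic stable spheres]
{Non-holomorphic stable minimal spheres in K\"ahler--Einstein surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
In this paper, we determine the compact K\"ahler--Einstein surfaces of nonnegative scalar curvature in which every stable minimal two-sphere is holomorphic: they are exactly the locally symmetric ones. The main case is that of K3 surfaces. We prove that \emph{every} Ricci-flat K\"ahler metric on a K3 surface has infinitely many area-minimizing surfaces, and infinitely many spheres of least area in their homotopy classes, which are holomorphic for no parallel complex structure. Examples were previously known only for special metrics. On a del Pezzo surface of degree at most five we find non-holomorphic minimizers for every K\"ahler metric.
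\end{abstract}

\maketitle

\section{Introduction}

\noindent Wirtinger's inequality shows that a closed complex curve in a K\"ahler manifold has least area in its homology class, and it has long been asked when a stable minimal surface must in turn be a complex curve. Lawson--Simons (\cite{LS}) proved that this is so in $\CP^n$, and Siu--Yau (\cite{SY}) proved it for spheres when the bisectional curvature is positive. Micallef (\cite{Mi}, \cite{M2}) proved it in flat $4$-tori, where all the parallel complex structures have to be allowed, and the product of two round spheres is treated in \cite{TU}. In a K\"ahler--Einstein surface of nonnegative scalar curvature the answer is also positive under extra hypotheses on the minimal surface, for instance if it is symplectic (\cite{Wo}) or if its normal bundle is positive enough (\cite{MW1}). For recent work in flat spaces see \cite{CKM}, \cite{ST} and \cite{LW}.

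\noindent Counterexamples are known in flat tori of higher dimension (\cite{AM}), in some K\"ahler--Einstein surfaces of negative curvature (\cite{Ar}) and in some K\"ahler--Einstein Fano manifolds of higher dimension (\cite{AL}). The question is especially natural on a K3 surface, where every nonzero class of square at least $-2$ is represented by a curve which is holomorphic for one of the parallel complex structures. Micallef--Wolfson (\cite{MW2}) found a Ricci-flat metric and a homology class whose area minimizers are not sums of such curves. Foscolo (\cite{Fo}) found Ricci-flat metrics near a collapsed limit which contain a strictly stable non-holomorphic sphere. Both constructions depend on a choice of the metric. They leave open whether Micallef's theorem holds for other Ricci-flat metrics.

\noindent Arezzo--Sun (\cite{AS}) made the metric itself the variable. They characterized holomorphic curves as the surfaces whose area is critical under changes of the K\"ahler potential, and they compared the resulting existence problem with the scheme of Sacks--Uhlenbeck (\cite{SU}). In this paper we ask for \emph{which} metrics the stable minimal spheres are all holomorphic. We give the complete answer for K\"ahler--Einstein surfaces of nonnegative scalar curvature.

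\vspace{.1in}

\noindent We begin with some notation. Let $M$ be a closed oriented Riemannian $4$-manifold. We identify $H_2(M)$ with $H^2(M)$ and write $\alpha\cdot\beta$ for the intersection form. A \emph{minimal surface} is a nonconstant conformal harmonic map from a closed connected Riemann surface, so branch points are allowed. It is \emph{stable} if the second variation of area is nonnegative.

\begin{definition}
A minimal surface in $M$ is \textbf{holomorphic} if its lift to the universal cover $\tilde M$ is $J$-holomorphic for some parallel orthogonal complex structure $J$ on $\tilde M$.
\end{definition}

\noindent Since $-J$ is allowed together with $J$, this includes the anti-holomorphic curves.

\noindent Suppose that $M$ is simply connected, so that $\pi_2(M)=H_2(M,\Z)$. For an integral class $\alpha$, let $\A(\alpha)$ be the infimum of the mass of integral cycles in $\alpha$. Let $\A_0(\alpha)\geq\A(\alpha)$ be the infimum of the area of Lipschitz maps $S^2\to M$ in $\alpha$. A minimal surface $\Sigma$ is \emph{homologically minimizing} if $\Area(\Sigma)=\A([\Sigma])$. It is a \emph{minimizing sphere} if it has genus zero and $\Area(\Sigma)=\A_0([\Sigma])$. Surfaces of both kinds are stable.

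\begin{definition}
A class $\varphi\in H^2(M,\R)$ is \textbf{admissible} if
\begin{equation*}
\varphi\cdot[\Sigma]\leq\Area(\Sigma)
\end{equation*}
for every holomorphic surface $\Sigma$. A closed oriented surface for which equality holds is called \textbf{tight} for $\varphi$.
\end{definition}

\noindent An admissible class acts like a calibration as far as holomorphic curves can tell, but it need not contain a form of comass one. Our first result exploits this difference. We call two oriented tangent planes \emph{compatible} if both are complex lines for one orthogonal complex structure on the tangent space, of either orientation.

\vspace{.1in}

\noindent \textbf{Theorem \ref{criterion}:} {\it Let $M$ be simply connected and let $\varphi$ be admissible. Suppose that a tight immersed sphere or torus meets a tight immersed sphere at a point where their tangent planes are not compatible. Then $M$ contains a minimizing sphere and a homologically minimizing surface which are not holomorphic.}

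\vspace{.1in}

\noindent The local ingredient is Morgan's theorem (\cite{Mo}) that an incompatible pair of planes does not minimize area. The comparison of minimizers with sums of curves, holomorphic for different complex structures, is also the basis of \cite{MW2}. The difficulty is that for a given metric we have no way to compute the angle at which two curves meet. We get around it by taking for one of the two surfaces an arbitrary fibre of a fibration. If all the fibres met the sphere compatibly, the sphere would be a section. On a K3 surface an argument in the intersection lattice produces a tight elliptic fibration together with a tight sphere which is not a section, and we obtain our main result.

\vspace{.1in}

\noindent \textbf{Theorem \ref{k3}:} {\it Let $M$ be a K3 surface with any Ricci-flat K\"ahler metric, let $\omega$ be the K\"ahler form of any parallel complex structure, and let $\varepsilon>0$. Then $M$ contains a minimizing sphere and a homologically minimizing surface, neither of them holomorphic, each satisfying}
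\begin{equation*}
\int_\Sigma\omega>(1-\varepsilon)\Area(\Sigma).
\end{equation*}
{\it In particular, there are infinitely many non-holomorphic surfaces of each kind.}

\vspace{.1in}

\noindent Thus Micallef's theorem characterizes the flat tori among compact hyperk\"ahler $4$-manifolds. On a K3 surface the converse to Wirtinger's inequality fails even for minimizers which come arbitrarily close to equality in it.

\noindent In positive curvature, conic bundles take the place of elliptic fibrations. Apart from one surface, the Einstein condition is not needed at all.

\vspace{.1in}

\noindent \textbf{Theorem \ref{delpezzo}:} {\it Let $M$ be a del Pezzo surface of degree at most five with any K\"ahler metric. Then $M$ contains a minimizing sphere and a homologically minimizing surface which are not holomorphic.}

\vspace{.1in}

\noindent So on these surfaces no choice of K\"ahler class and potential makes all the spheres of Sacks--Uhlenbeck holomorphic. In degree six the fibration argument gives nothing, because the torus symmetry makes the relevant intersections compatible. There we use the Einstein equation instead.

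\vspace{.1in}

\noindent \textbf{Theorem \ref{toric}:} {\it The del Pezzo surface of degree six, with a K\"ahler--Einstein metric, contains an embedded totally geodesic Lagrangian sphere which is stable.}

\vspace{.1in}

\noindent Together with the known positive results, these theorems give the classification.

\vspace{.1in}

\noindent \textbf{Theorem \ref{classification}:} {\it Let $M$ be a compact K\"ahler--Einstein surface of nonnegative scalar curvature. Every stable minimal sphere in $M$ is holomorphic if and only if $M$ is locally symmetric. If $M$ is simply connected, the same equivalence holds for stable minimal surfaces of arbitrary genus.}

\vspace{.1in}

\noindent We do not know whether the surfaces of Theorems \ref{k3} and \ref{delpezzo} are embedded, or free of branch points. Among simply connected K\"ahler--Einstein surfaces, the only ones that we leave undecided are those of general type with $p_g=0$ (Remark \ref{negative}).

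\vspace{.1in}

\noindent Here is the plan of the paper. Section 2 contains the criterion, which we apply to K3 surfaces in Section 3 and to del Pezzo surfaces in Section 4. Section 5 treats degree six, and Section 6 proves the classification. The lattice argument needed in Section 3 is given in Appendix A.

\vspace{.2in}

\section{Admissible classes and non-holomorphic minimizers}

\noindent Let $P$ be an oriented plane in the oriented Euclidean space $\R^4$, with positive orthonormal basis $e_1,e_2$. Set $p=e_1-\sqrt{-1}e_2$. The plane $P$ is a complex line for exactly two orthogonal complex structures. We call them $J^+(P)$ and $J^-(P)$, according to the orientation that they induce on $\R^4$.

\noindent The $(1,0)$-spaces of the orthogonal complex structures are the maximal isotropic subspaces of $\C^4$ for the complex bilinear extension of the metric. Hence, if $Q$ is a second oriented plane with associated vector $q$, then
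\begin{equation}\label{compatible}
P,Q \mbox{ are compatible}\iff\langle p,q\rangle=0\iff J^+(P)=J^+(Q)\ \mbox{ or }\ J^-(P)=J^-(Q).
\end{equation}
Distinct compatible planes are transverse, since they are distinct complex lines.

\noindent We need Morgan's theorem with control on the topology of the competitor, so we include the short computation.

\begin{lemma}\label{neck}
Suppose that two oriented immersed surfaces in $M$ meet at $x$ with incompatible tangent planes. Then one can remove a small disc about $x$ from each surface, and insert an annulus with the same oriented boundary, in such a way that the total area strictly decreases. The annulus lies in a small ball about $x$.
\end{lemma}

\textbf{Proof:} Consider first the unit discs in two incompatible planes $P,Q\subset\R^4$. After rotating the basis of $Q$ we may assume that $\kappa=\frac12\langle p,q\rangle$ is real and positive. Set
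\begin{equation*}
X(s,\theta)=\frac{\sinh(T-s)}{\sinh T}\,\mathrm{Re}(e^{\sqrt{-1}\theta}p)+\frac{\sinh s}{\sinh T}\,\mathrm{Re}(e^{-\sqrt{-1}\theta}q),\qquad 0\leq s\leq T.
\end{equation*}
Suitably oriented, this annulus has the same boundary as the sum of the two discs. The mean over $\theta$ of the scalar product of the two circles is $\kappa$, and the same holds for their $\theta$-derivatives. Therefore
\begin{equation*}
\Area(X)\leq\frac12\int|\nabla X|^2=2\pi\,\frac{\cosh T-\kappa}{\sinh T}.
\end{equation*}
This is less than $2\pi$ as soon as $e^{-T}<\kappa$.

\noindent In $M$, rescale normal coordinates at $x$ by a large factor. The metric converges smoothly to the Euclidean one, and the two surfaces converge to their tangent planes. A small perturbation of $X$ is then the required annulus.
\hfill Q.E.D.

\vspace{.1in}

\noindent For the rest of this section $M$ is simply connected. Fix a Euclidean norm on $H_2(M,\R)$. Integrating a basis of closed forms gives a constant $C_0$ with
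\begin{equation}\label{norm}
|\alpha|\leq C_0\,\A(\alpha).
\end{equation}
So only finitely many integral classes lie below a given area, and $\A\geq\varepsilon_0>0$ on nonzero classes. We use two standard existence theorems.

\begin{enumerate}
\item[(E1)] Every integral class $\alpha$ contains a cycle of mass $\A(\alpha)$ (\cite{FF}). This cycle is a finite sum of minimal surfaces whose areas add up to $\A(\alpha)$ (\cite{Ch}, \cite{DSS}).
\item[(E2)] If $\alpha\neq0$ contains no minimizing sphere, then for every $\eta>0$ there are nonzero classes with $\alpha=\alpha_1+\alpha_2$ and $\A_0(\alpha_1)+\A_0(\alpha_2)<\A_0(\alpha)+\eta$ (\cite{SU}, Section 5). The statement there concerns the energy, whose infimum on spheres agrees with that of the area.
\end{enumerate}

\noindent We can now prove the criterion, in a slightly more precise form.

\begin{theorem}\label{criterion}
Let $M$ be simply connected and let $\varphi$ be admissible. Let $F$ be a tight immersed sphere or torus, and let $C$ be a tight immersed sphere. Suppose that they meet at a point $x$ with incompatible tangent planes. Then there are a minimizing sphere and a homologically minimizing surface, each satisfying
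\begin{equation}\label{violate}
\Area(\Sigma)<\varphi\cdot[\Sigma].
\end{equation}
In particular, neither is holomorphic.
\end{theorem}

\textbf{Proof:} We first find an integral class $\alpha$ with
\begin{equation}\label{cheap}
\A_0(\alpha)<\varphi\cdot\alpha.
\end{equation}
Let $\eta_0>0$ be the area saved by Lemma \ref{neck} at $x$. If $F$ is a sphere, the surgery produces a sphere, and we take $\alpha=[F]+[C]$.

\noindent If $F$ is a torus, parametrize it by $\R^2/\Z^2$, with the removed disc inside the open unit square. Two adjacent sides of this square give loops in $M$, which bound Lipschitz discs $D_1$ and $D_2$. Restrict the parametrization to $[0,n]^2$. Its boundary is a product of $4n$ of these loops, and we fill it with the corresponding $4n$ discs. Each $D_i$ is used $n$ times with each orientation. We obtain a sphere in the class $n^2[F]$, of area $n^2\Area(F)+O(n)$.

\noindent In each of the $n^2$ unit squares, attach a separate copy of $C$ by the annulus of Lemma \ref{neck}. The result is again a sphere. It lies in the class $\alpha=n^2([F]+[C])$ and has area
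\begin{equation*}
n^2\big(\Area(F)+\Area(C)-\eta_0\big)+O(n)=\varphi\cdot\alpha-n^2\eta_0+O(n).
\end{equation*}
So (\ref{cheap}) holds for large $n$.

\noindent Among the classes satisfying (\ref{cheap}), choose $\alpha$ with $\A_0(\alpha)$ smallest. Suppose that it contains no minimizing sphere, and apply (E2) with $\eta<\min\{\varepsilon_0,\varphi\cdot\alpha-\A_0(\alpha)\}$. One of the $\alpha_i$ then satisfies (\ref{cheap}), and $\A_0(\alpha_i)<\A_0(\alpha)+\eta-\varepsilon_0<\A_0(\alpha)$. This is a contradiction. So $\alpha$ contains a minimizing sphere, and this sphere satisfies (\ref{violate}).

\noindent Finally, $\A(\alpha)<\varphi\cdot\alpha$, so one of the minimal surfaces given by (E1) satisfies (\ref{violate}). It is homologically minimizing, since otherwise we could replace it and lower the mass of the sum.
\hfill Q.E.D.

\begin{remark}
{\rm The function $\A_0$ is subadditive, so it is bounded by a multiple of the norm. Hence (\ref{cheap}) holds for all sufficiently large integral classes in an open cone about $\alpha$. In each application below, therefore, a set of homology classes of positive lower density has no minimizer which is a sum of holomorphic curves.}
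\end{remark}

\vspace{.2in}

\section{K3 surfaces with an arbitrary Ricci-flat metric}

\noindent Let $M$ be a K3 surface with a Ricci-flat K\"ahler metric, scaled so that the K\"ahler class has square $1$. We refer to \cite{BHPV}, Chapter VIII, for the facts recalled here. The lattice $\Lambda=H^2(M,\Z)$ is even and unimodular, of signature $(3,19)$. The metric splits
\begin{equation*}
H^2(M,\R)=H^+\oplus H^-
\end{equation*}
into self-dual and anti-self-dual classes. We use the Euclidean norm $|x|^2=x^+\cdot x^+-x^-\cdot x^-$.

\noindent The holonomy is $SU(2)$. So the parallel complex structures are the $J_u$, where $u\in H^+$ is a unit vector and is the K\"ahler class of $J_u$. A class $x$ has type $(1,1)$ for $J_u$ exactly when $x^+\in\R u$. In particular, a $J_u$-holomorphic curve $D$ satisfies
\begin{equation}\label{area}
[D]^+=\Area(D)\,u.
\end{equation}
A \emph{root} is a class $\delta\in\Lambda$ with $\delta^2=-2$. By adjunction, an irreducible curve either has nonnegative square, or is a smooth rational curve whose class is a root. By Riemann--Roch, every root has $\delta^+\neq0$ and is the class of an effective divisor for $J_u$, where $u=\delta^+/|\delta^+|$. Thus $|\delta^+|\geq\varepsilon_0$.

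\vspace{.1in}

\noindent Let $f\in\Lambda$ be primitive with $f^2=0$, so that $|f^+|=|f^-|>0$. For a root $\delta$ set
\begin{equation*}
k=k_f(\delta)=-f\cdot\delta,\qquad \gamma=\gamma_f(\delta)=|f^+||\delta^+|-f^+\cdot\delta^+\geq0.
\end{equation*}
Thus $\gamma=0$ exactly when $\delta^+$ is a positive multiple of $f^+$. Write
\begin{equation}\label{split}
\delta=tf+\zeta,\qquad t=\frac{|\delta^+|}{|f^+|}>0.
\end{equation}
Expanding $|\zeta^+|^2$, and using $\zeta^2=-2+2tk$, we get
\begin{equation}\label{zeta}
|\zeta^+|^2=2t\gamma,\qquad |\zeta^-|^2=2-2t(k-\gamma).
\end{equation}
Consequently, if $k\geq1$ and $\gamma\leq ck$ with $0\leq c<1$, then
\begin{equation}\label{bounds}
tk\leq\frac1{1-c},\qquad|\zeta^+|^2\leq\frac{2c}{1-c},\qquad|\zeta^-|^2\leq2.
\end{equation}
For given $f$ and $c$ only finitely many roots satisfy these bounds. Hence the infimum
\begin{equation*}
c(f)=\inf\left\{\frac{\gamma_f(\delta)}{k_f(\delta)}\ :\ \delta\mbox{ a root with }k_f(\delta)\geq1\right\}
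\end{equation*}
is attained whenever it is less than $1$. The next statement is proved in Appendix A.

\begin{proposition}\label{lattice}
Let $e\in\Lambda$ be primitive with $e^2=0$. There are a constant $c_*>0$ and primitive classes $f_n\in\Lambda$ with $f_n^2=0$ such that:
\begin{enumerate}
\item[(a)] $f_n^+/|f_n^+|\to e^+/|e^+|$ and $c(f_n)\to0$;
\item[(b)] no root has $\gamma_{f_n}=0$ and $k_{f_n}\geq0$;
\item[(c)] every root with $k_{f_n}=1$ has $\gamma_{f_n}\geq c_*$.
\end{enumerate}
\end{proposition}

\noindent With this in hand we turn to the main theorem.

\begin{theorem}\label{k3}
Let $M$ be a K3 surface with any Ricci-flat K\"ahler metric, let $\omega$ be the K\"ahler form of any parallel complex structure, and let $\varepsilon>0$. Then $M$ contains a minimizing sphere and a homologically minimizing surface, neither of them holomorphic, each satisfying $\int_\Sigma\omega>(1-\varepsilon)\Area(\Sigma)$. In particular, there are infinitely many non-holomorphic surfaces of each kind.
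\end{theorem}

\textbf{Proof:} The rational isotropic lines are dense among the real isotropic lines. So we can choose $e$ with $e^+/|e^+|$ as close to $[\omega]$ as we wish. Take $f=f_n$ from Proposition \ref{lattice}, with $n$ large, and put
\begin{equation}\label{phi}
\ell=|f^+|,\qquad u=\frac{f^+}{\ell},\qquad c=c(f),\qquad \varphi=u-\frac c\ell\,f.
\end{equation}
By (a) and (b) the infimum $c$ is attained, and $0<c<\min\{c_*,1\}$. By (a) we can also make $|\varphi-[\omega]|$ as small as we wish.

\vspace{.1in}

\noindent \emph{Step 1: $\varphi$ is admissible.} By (\ref{area}) it is enough to show that $\varphi\cdot\alpha\leq|\alpha^+|$ whenever $\alpha\in\Lambda$ and $\alpha^2\geq-2$. For a root we have
\begin{equation}\label{roots}
|\delta^+|-\varphi\cdot\delta=\frac{\gamma_f(\delta)-c\,k_f(\delta)}{\ell}\geq0.
\end{equation}
If $\alpha^2\geq0$, then $|\alpha^-|\leq|\alpha^+|$, and so
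\begin{equation}\label{positive}
\varphi\cdot\alpha=(1-c)\,u\cdot\alpha-\frac c\ell\,f^-\cdot\alpha^-\leq(1-c)\,u\cdot\alpha+c\,|\alpha^+|\leq|\alpha^+|.
\end{equation}
Equality in (\ref{positive}) requires $u\cdot\alpha=|\alpha^+|$.

\vspace{.1in}

\noindent \emph{Step 2: a fibration by tight tori.} In this step the complex structure is $J_u$. By (b), every smooth rational curve has positive product with $f$. Any other irreducible curve lies, like $f$, in the closed positive cone of $H^{1,1}$. Hence $f$ is nef.

\noindent By Riemann--Roch the linear system of $f$ has positive dimension. Write $f=P+Z$, where $P$ is the moving part and $Z$ is the fixed part. Since $f$ is nef and $f^2=0$, we get $f\cdot P=0$. As $P^2\geq0$, the Hodge index theorem shows that $P$ is a positive multiple of $f$. Since $f$ is primitive and $Z$ is effective, $Z=0$.

\noindent A general pencil in the system therefore has no base points. It defines a holomorphic map
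\begin{equation*}
\pi:M\to\CP^1
\end{equation*}
with fibre class $f$. Because $f$ is primitive, the fibres are connected and none is multiple. The smooth fibres are tori, by adjunction. A component of a reducible fibre would give a root with $\gamma=k=0$, which (b) excludes. So all fibres are reduced, and the critical points of $\pi$ are isolated. Every fibre has area $\ell=\varphi\cdot f$, and is thus tight.

\vspace{.1in}

\noindent \emph{Step 3: a tight sphere which is not a section.} Let $\delta$ be a root which attains $c$, and set $u'=\delta^+/|\delta^+|$. Since $\gamma_f(\delta)>0$, we have $u'\neq u$. In the notation of (\ref{split}), $\zeta^+=|\delta^+|(u'-u)$. So (\ref{bounds}) gives
\begin{equation*}
\varepsilon_0^2\,|u'-u|^2\leq\frac{2c}{1-c},
\end{equation*}
and for large $n$ we also have $u'\neq-u$.

\noindent Represent $\delta$ by an effective divisor for $J_{u'}$. By (\ref{roots}) this divisor is tight, and by Step 1 so is each of its irreducible components. Let $C$ be one of them. As $u'\neq u$, equality cannot hold for $[C]$ in (\ref{positive}). So $C$ is a smooth rational curve, and (\ref{roots}) gives
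\begin{equation*}
c\,k_f([C])=\gamma_f([C])>0.
\end{equation*}
Thus $k_f([C])\geq1$. The value $1$ is excluded by (c), because $c<c_*$. Hence
\begin{equation}\label{degree}
f\cdot[C]\leq-2.
\end{equation}

\noindent To go on, we need the following lemma.

\begin{lemma}\label{section}
Let $\pi:M\to\CP^1$ be a $J_u$-holomorphic map with isolated critical points. Let $C$ be a smooth rational curve for $J_{u'}$, where $u'\neq\pm u$. If every smooth fibre meets $C$ only with compatible tangent planes, then $\pi|_C$ is a diffeomorphism.
\end{lemma}

\noindent \textbf{Proof of Lemma \ref{section}:} For $x\in C$, let $L_x$ be the unique oriented plane with
\begin{equation*}
J^+(L_x)=J_u,\qquad J^-(L_x)=J^-(T_xC).
\end{equation*}
It is a $J_u$-complex line. It is compatible with $T_xC$ and different from it, so it is transverse to $C$.

\noindent Since $u'\neq\pm u$, the surface $C$ is totally real for $J_u$. In particular, the points of $C$ on smooth fibres are dense in $C$. At such a point the tangent plane of the fibre has $J^+=J_u\neq J_{u'}$. By (\ref{compatible}) and the hypothesis, this plane is $L_x$. By continuity,
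\begin{equation}\label{kernel}
d\pi(L_x)=0\qquad\mbox{for all }x\in C.
\end{equation}

\noindent We claim that $C$ contains no critical point of $\pi$. An Einstein metric is real analytic in harmonic coordinates, and the holomorphic coordinates of all the parallel complex structures are harmonic. So $C$ and $L$ are real analytic. Near a given $x\in C$, span $L$ by a nowhere vanishing real analytic vector field $X$ of type $(1,0)$ along $C$. As $C$ is totally real and of real dimension two, $X$ extends to a $J_u$-holomorphic vector field near $x$.

\noindent The holomorphic function $d\pi(X)$ vanishes on $C$ by (\ref{kernel}), and hence it vanishes identically. So in suitable local coordinates $\pi$ depends on only one of the two variables. Such a function has no isolated critical point, which proves the claim.

\noindent It follows that $\ker d\pi=L_x$ at every $x\in C$. This plane is transverse to $C$, so $\pi|_C$ is a local diffeomorphism from a sphere to a sphere. It is therefore a diffeomorphism.
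\hfill Q.E.D.

\vspace{.1in}

\textbf{Proof of Theorem \ref{k3} (continued):} The degree of $\pi|_C$ is $f\cdot[C]$. By (\ref{degree}) and Lemma \ref{section}, some smooth fibre $F$ meets $C$ with incompatible tangent planes. Theorem \ref{criterion} now gives a minimizing sphere and a homologically minimizing surface, neither of them holomorphic. By (\ref{violate}) and (\ref{norm}), each satisfies
\begin{equation*}
\Area(\Sigma)<\varphi\cdot[\Sigma]\leq\int_\Sigma\omega+C_0\,|\varphi-[\omega]|\,\Area(\Sigma).
\end{equation*}
This is the required inequality once $C_0|\varphi-[\omega]|<\varepsilon$.

\noindent For a non-holomorphic surface the ratio $\int_\Sigma\omega/\Area(\Sigma)$ is strictly less than $1$, and it is unchanged by passing to a branched cover. Letting $\varepsilon\to0$, we obtain infinitely many surfaces of each kind with distinct images.
\hfill Q.E.D.

\vspace{.2in}

\section{The Fano case: del Pezzo surfaces of degree at most five}

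\noindent Let $(M,J)$ be a del Pezzo surface of degree $9-r\leq6$. It is the blow-up of $\CP^2$ at $r\geq3$ points, and $H^2(M,\Z)$ has the usual basis $h,e_1,\dots,e_r$. We recall the following facts from \cite{Do}, Chapter 8.

\begin{enumerate}
\item[(D1)] The $(-1)$-curves, called \emph{lines}, are finite in number and generate the cone of curves.
\item[(D2)] The Weyl group $\mathcal W$ is a finite group of isometries of $H^2(M,\Z)$, and it permutes the classes of the lines transitively.
\item[(D3)] Each class in the $\mathcal W$-orbit of $h-e_1$ is the fibre class of a conic bundle $M\to\CP^1$. Every fibre is a smooth rational curve, or a pair of lines crossing transversally.
\end{enumerate}
We call the classes in (D3) \emph{conic classes}.

\noindent For any K\"ahler metric on $M$, the only parallel complex structures are $\pm J$. Indeed, $p_g=0$, so every parallel $2$-form has type $(1,1)$. If such a form were not a multiple of the K\"ahler form, its eigenspaces would split $M$ as a product of two spheres, whereas $b_2(M)\geq4$.

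\noindent Let $\bar E$ denote a complex curve $E$ with the opposite orientation. By (\ref{compatible}), the tangent planes of a complex curve $F$ and of $\bar E$ at a common point are compatible exactly when $F$ and $E$ are orthogonal there.

\begin{theorem}\label{delpezzo}
Let $M$ be a del Pezzo surface of degree at most five with any K\"ahler metric. Then $M$ contains a minimizing sphere and a homologically minimizing surface which are not holomorphic.
\end{theorem}

\textbf{Proof:} Let $\omega$ be the K\"ahler form. Let $E$ be a line of least area, and call this area $a$. Let $k\geq1$ be the maximum of $f\cdot[E]$ over all conic classes $f$. By (D2) the same number is obtained for every line. For a conic class $f$ with $f\cdot[E]=k$, set
\begin{equation*}
\varphi_f=[\omega]-\frac{2a}{k}\,f.
\end{equation*}
Every line $E'$ satisfies
\begin{equation*}
0\leq\frac{2a}k\,f\cdot[E']\leq2a\leq2\Area(E').
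\end{equation*}
By (D1) it follows that $|\varphi_f\cdot[D]|\leq\Area(D)$ for every complex curve $D$. So $\varphi_f$ is admissible.

\noindent The sphere $\bar E$ is tight for $\varphi_f$, since $\varphi_f\cdot[\bar E]=-a+2a$. Every irreducible component $F$ of a fibre of the conic bundle is also a tight sphere, since $f\cdot[F]=0$. By Theorem \ref{criterion}, it remains to find such an $f$ and $F$ for which $F$ meets $E$ non-orthogonally.

\noindent Suppose first that $k\geq2$, and take any $f$ with $f\cdot[E]=k$. The conic bundle restricts to a map $E\to\CP^1$ of degree $k$, which has a critical point $x$. If the fibre through $x$ is smooth at $x$, then it is tangent to $E$. Otherwise two of its components cross transversally at $x$, and they cannot both be orthogonal to $E$.

\noindent Suppose now that $k=1$. Since $r\geq4$, we have the conic classes $h-e_1$ and $h-e_2$ and the line $h-e_3-e_4$. All the products of two of these three classes equal $1$. By (D2) there are conic classes $f,f'$ with
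\begin{equation*}
f\cdot[E]=f'\cdot[E]=f\cdot f'=1.
\end{equation*}
Through a general point of $E$ there passes one smooth fibre of each of the two bundles. These fibres are transverse, because $f\cdot f'=1$. So one of them is not orthogonal to $E$, and we use the corresponding class $\varphi_f$ or $\varphi_{f'}$.
\hfill Q.E.D.

\vspace{.2in}

\section{The toric case: the del Pezzo surface of degree six}

\noindent Let $M$ be the blow-up of $\CP^1\times\CP^1$ at the points $(0,\infty)$ and $(\infty,0)$. This is the del Pezzo surface of degree six, and it admits K\"ahler--Einstein metrics (see \cite{Ti}). The anti-holomorphic involution
\begin{equation*}
\iota(z_1,z_2)=(\bar z_2,\bar z_1)
\end{equation*}
lifts to $M$ and exchanges the two exceptional curves. Its fixed set is the sphere
\begin{equation*}
L=\{(z,\bar z):z\in\CP^1\}.
\end{equation*}

\noindent The identity component of the automorphism group is $(\C^*)^2$. By \cite{Ma} and \cite{BM}, the K\"ahler metrics with $\mathrm{Ric}=\frac12g$ are invariant under the compact torus and form one free orbit of $(\R_{>0})^2$. This orbit is an affine plane on which $\iota$ acts as an affine involution, so $\iota$ fixes one of the metrics. They are all isometric, and we work with the fixed one. Then $L$ is totally geodesic and Lagrangian.

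\noindent On $(\C^*)^2$ write $z_j=e^{\rho_j+\sqrt{-1}\theta_j}$, and let $e^{-\psi}d\rho_1d\theta_1d\rho_2d\theta_2$ be the volume form. The function $\psi$ depends only on $(\rho_1,\rho_2)$ and is symmetric in them. The Einstein equation says that $\omega=2\sqrt{-1}\partial\bar\partial\psi$, that is,
\begin{equation}\label{MA}
g=\sum_{j,k}\psi_{jk}\,(d\rho_jd\rho_k+d\theta_jd\theta_k),\qquad\det(\psi_{jk})=e^{-\psi}.
\end{equation}

\noindent The metric is not known explicitly, but one inequality will be enough. Its proof uses the classical reduction of Einstein metrics with two commuting Killing fields to harmonic maps into the hyperbolic plane, which goes back to Ernst (\cite{Er}).

\begin{lemma}\label{acute}
We have $\psi_{12}\geq0$ on $(\C^*)^2$.
\end{lemma}

\textbf{Proof:} Let $G=(\psi_{jk})$ and $G^{-1}=(\psi^{jk})$. The cofactor matrix of a Hessian is divergence free, so on invariant functions the Laplacian of $M$ is $\sum\psi^{jk}\partial_j\partial_k$. Differentiating $\log\det G=-\psi$ twice gives
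\begin{equation*}
\Delta G=\sum_{j,k}\psi^{jk}(\partial_jG)\,G^{-1}(\partial_kG)-G,
\end{equation*}
which means that $\mathrm{div}(G^{-1}\nabla G)=-I$. Put $H=G/\sqrt{\det G}$. Taking trace-free parts, we get $\mathrm{div}(H^{-1}\nabla H)=0$. In an orthonormal frame this reads
\begin{equation*}
\Delta H=H\sum_iY_i^2,\qquad Y_i=H^{-1}\nabla_iH.
\end{equation*}
Each $Y_i$ is a trace-free $2\times2$ matrix with real eigenvalues, so $Y_i^2$ is a nonnegative multiple of $I$. Hence $v=H_{12}$ satisfies
\begin{equation}\label{maxprinciple}
\Delta v=qv,\qquad q\geq0.
\end{equation}

\noindent With $K_j=\partial/\partial\theta_j$ we have $v=\langle K_1,K_2\rangle/|K_1\wedge K_2|$. The surface $M$ is covered by the three charts
\begin{equation*}
(a,b)=(z_1,z_2),\qquad(z_1,z_1^{-1}z_2^{-1}),\qquad(z_1z_2,z_2^{-1})
\end{equation*}
and their images under $(z_1,z_2)\mapsto(z_1^{-1},z_2^{-1})$. Let $K_a,K_b$ generate the rotations of $a$ and $b$. Up to a common sign, the pair $(K_1,K_2)$ is respectively
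\begin{equation*}
(K_a,K_b),\qquad(K_a-K_b,-K_b),\qquad(K_a,K_a-K_b).
\end{equation*}
In each case $\langle K_1,K_2\rangle\geq-|\langle K_a,K_b\rangle|$ and $|K_1\wedge K_2|=|K_a\wedge K_b|$. So $v\geq-C|g_{a\bar b}|$ on compact subsets of the chart.

\noindent Torus invariance forces $g_{a\bar b}=0$ on $\{ab=0\}$. Thus $\liminf v\geq0$ at every point of $M\setminus(\C^*)^2$. The maximum principle for (\ref{maxprinciple}) now gives $v\geq0$.
\hfill Q.E.D.

\begin{theorem}\label{toric}
The del Pezzo surface of degree six, with a K\"ahler--Einstein metric, contains an embedded totally geodesic Lagrangian sphere which is stable.
\end{theorem}

\textbf{Proof:} We show that $L$ is stable. Let $V$ be a normal field and let $\beta=\omega(V,\cdot)|_L$. By Oh's formula (\cite{Oh}), the second variation of area is
\begin{equation*}
\int_L|d\beta|^2+|d^*\beta|^2-\frac12|\beta|^2.
\end{equation*}
On a two-sphere, the Hodge Laplacian on $1$-forms has as its eigenvalues the nonzero eigenvalues on functions. So we must prove that $\lambda_1(L)\geq\frac12$.

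\noindent Parametrize $L$ by $\rho_1=\rho_2=x$ and $\theta_1=-\theta_2=\theta$, and set $U(x)=\psi(x,x)$. On $L$ we have $\psi_{11}=\psi_{22}$. By (\ref{MA}) the induced metric is $A\,dx^2+B\,d\theta^2$, where
\begin{equation*}
A=2(\psi_{11}+\psi_{12})=U'',\qquad B=2(\psi_{11}-\psi_{12}),\qquad AB=4e^{-U}.
\end{equation*}
Near $(0,0)$ the function $e^{-\psi}$ is $|z_1z_2|^2$ times a smooth positive function, and the analogous statement holds near $(\infty,\infty)$. Hence $\mu=U'$ is a smooth function on $L$, which increases from $-4$ to $4$. We use it as a coordinate. Set
\begin{equation*}
W=\sqrt{AB}=2e^{-U/2},\qquad\sigma=\sqrt{B/A}.
\end{equation*}
Then the induced metric is $\sigma\,(W^{-1}d\mu^2+Wd\theta^2)$, and
\begin{equation}\label{W}
\frac{dW}{d\mu}=-\frac{\sigma\mu}2,\qquad W(\pm4)=0.
\end{equation}
Lemma \ref{acute} says that $\sigma\leq1$. Integrating (\ref{W}) from the nearer endpoint, we obtain
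\begin{equation}\label{Wbound}
W\leq\frac{16-\mu^2}4.
\end{equation}

\noindent We separate variables. By (\ref{W}), $\mu$ is an eigenfunction with eigenvalue $\frac12$. So each of the caps $\{\mu>0\}$ and $\{\mu<0\}$ has first Dirichlet eigenvalue $\frac12$. A nonconstant rotation invariant eigenfunction vanishes on some circle, and therefore has a nodal domain inside one of these caps. Its eigenvalue is thus at least $\frac12$.

\noindent Now consider an eigenfunction $h(\mu)e^{\sqrt{-1}m\theta}$, with $m\neq0$, $h$ real and eigenvalue $\lambda$. Then $h(\pm4)=0$. We have
\begin{equation*}
Wh'^2+\frac{\mu^2}{16W}h^2\geq-\frac\mu2hh',\qquad\frac{1-\mu^2/16}{W}\geq\frac14,
\end{equation*}
the second inequality by (\ref{Wbound}). Integrating over $-4\leq\mu\leq4$, we find
\begin{equation*}
\lambda\int\sigma h^2=\int Wh'^2+\frac{m^2}Wh^2\geq-\int\frac\mu2hh'+\frac14\int h^2=\frac12\int h^2\geq\frac12\int\sigma h^2.
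\end{equation*}
So $\lambda\geq\frac12$ in this case too.
\hfill Q.E.D.

\vspace{.2in}

\section{K\"ahler--Einstein surfaces with nonnegative scalar curvature}

\noindent It remains to put the three cases together.

\begin{theorem}\label{classification}
Let $M$ be a compact K\"ahler--Einstein surface of nonnegative scalar curvature. Every stable minimal sphere in $M$ is holomorphic if and only if $M$ is locally symmetric. If $M$ is simply connected, the same equivalence holds for stable minimal surfaces of arbitrary genus.
\end{theorem}

\textbf{Proof:} Suppose that the scalar curvature is zero. Then either $M$ is flat, or its universal cover is a K3 surface (\cite{BHPV}). A flat $M$ is not simply connected and contains no minimal sphere. In the other case $M$ is not locally symmetric. Theorem \ref{k3} gives a non-holomorphic stable sphere in the cover, and its projection to $M$ has the same second variation.

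\noindent Suppose that the scalar curvature is positive. Then $M$ is a del Pezzo surface, and by \cite{Ma} it is not the blow-up of $\CP^2$ at one or two points. If its degree is at most six, it is not locally symmetric, and Theorem \ref{delpezzo} or Theorem \ref{toric} gives a non-holomorphic stable sphere. In the second case we use that a Lagrangian surface is not holomorphic for $\pm J$, the only parallel complex structures.

\noindent The surfaces left are $\CP^2$ and $\CP^1\times\CP^1$, whose K\"ahler--Einstein metrics are symmetric by \cite{BM}. For these the result is known (\cite{LS}, \cite{TU}), and branch points can be included as follows. A stable minimal surface is stable as a harmonic map. A stable harmonic map from a compact Riemann surface to $\CP^n$ is holomorphic or anti-holomorphic (\cite{BBBR}). We apply this to $\CP^2$, or to each factor of $\CP^1\times\CP^1$.
\hfill Q.E.D.

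\begin{remark}\label{negative}
{\rm Let $M$ be a simply connected K\"ahler--Einstein surface of negative scalar curvature. It is neither hyperk\"ahler nor a product, so its parallel complex structures are $\pm J$. By (E2) the minimizing spheres generate $H_2(M,\Z)$. If $p_g>0$, one of them has a class which is not of type $(1,1)$, and so it is not holomorphic. Our methods do not decide the case $p_g=0$.}
\end{remark}

\vspace{.2in}

\begin{appendix}

\section{}

\noindent In this appendix we prove Proposition \ref{lattice}, with the notation of Section 3. We construct each $f_n$ together with a root for which $k=2$ and $\gamma$ is small, and we choose $f_n$ generically otherwise.

\vspace{.1in}

\noindent Since $\Lambda$ is even and unimodular, there is $e'\in\Lambda$ with $e'^2=0$ and $e\cdot e'=1$. The orthogonal complement $\Lambda_0$ of $e$ and $e'$ is even and unimodular of signature $(2,18)$, so it contains a root $\rho$. For $\xi\in\Lambda_0$ set
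\begin{equation*}
\delta_\xi=2e'+\rho+2\xi-(\rho\cdot\xi+\xi^2)\,e,\qquad f_\xi=e+2\delta_\xi.
\end{equation*}
Then
\begin{equation}\label{products}
\delta_\xi^2=-2,\qquad f_\xi^2=0,\qquad e\cdot f_\xi=4,\qquad f_\xi\cdot\delta_\xi=-2.
\end{equation}
The class $f_\xi$ is primitive, because its $e'$-coefficient is $4$ and its $e$-coefficient is odd.

\noindent Put $e^*=(e^+-e^-)/(2|e^+|^2)$, so that $(e^*)^2=0$ and $e\cdot e^*=1$. Let $N$ be the orthogonal complement of $e^+$ and $e^-$. It splits as $N^+\oplus N^-$, with $N^\pm\subset H^\pm$ and $\dim N^+=2$. Every real class can be written as
\begin{equation*}
x=(e\cdot x)\,e^*+x_N+(e^*\cdot x)\,e,\qquad x_N\in N.
\end{equation*}
The map $x\mapsto x_N$ sends $\Lambda\cap e^\perp=\Z e\oplus\Lambda_0$ onto a lattice $\Lambda_N$ in $N$.

\noindent For $\lambda\in N$ with $\lambda^2\neq0$, let $s_\lambda(x)=x-2(\lambda\cdot x)\lambda/\lambda^2$ be the reflection in $\lambda$. Choose $\lambda_*\in N$ with $|\lambda_*|=1$, $\lambda_*^2<0$ and $\lambda_*^+\neq0$, such that for every nonzero $x\in\Lambda_N$:
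\begin{enumerate}
\item[(G1)] $s_{\lambda_*}(x)\notin N^-$;
\item[(G2)] $x^+$ is not a nonzero multiple of $\lambda_*^+$.
\end{enumerate}
This is possible because each $x$ excludes only a proper algebraic subset of $N$. For (G2) this holds since $\dim N^+=2$. For (G1) the excluded set is given by $\lambda^2x^+=2(\lambda\cdot x)\lambda^+$. If $x^+\neq0$, this equation fails for nonzero $\lambda\in N^-$. If $x^+=0$, it fails whenever $\lambda\cdot x\neq0$ and $\lambda^+\neq0$.

\noindent The $N$-component of $f_\xi$ is $4\xi_N$ plus a fixed vector. So we can choose $\xi_n\in\Lambda_0$ such that $f_n=f_{\xi_n}$ has the form
\begin{equation}\label{fn}
f_n=4e^*+\lambda_n+j_ne,\qquad|\lambda_n|\to\infty,\qquad\frac{\lambda_n}{|\lambda_n|}\to\lambda_*.
\end{equation}
From $f_n^2=0$ we get $j_n=-\lambda_n^2/8$. For large $n$ this is positive and comparable to $|\lambda_n|^2$, and $\lambda_n^+\neq0$.

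\vspace{.1in}

\textbf{Proof of Proposition \ref{lattice}:} By (\ref{fn}), the direction of $f_n^+$ converges to that of $e^+$, and differs from it for large $n$. The lengths of $f_n^+$ and $\delta_{\xi_n}^+$ are comparable to $|\lambda_n|^2$, their product is positive, and
\begin{equation*}
|f_n^+\wedge\delta_{\xi_n}^+|=\tfrac12|f_n^+\wedge e^+|=\tfrac12|e^+||\lambda_n^+|.
\end{equation*}
Therefore
\begin{equation}\label{small}
0<\gamma_{f_n}(\delta_{\xi_n})\leq\frac{|f_n^+\wedge\delta_{\xi_n}^+|^2}{|f_n^+||\delta_{\xi_n}^+|}=O(|\lambda_n|^{-2}).
\end{equation}
Since $k_{f_n}(\delta_{\xi_n})=2$, this proves (a).

\noindent We show that (b) and (c) hold after finitely many $n$ are discarded. If not, then along a subsequence there are roots $\delta_n$ whose invariants with respect to $f_n$ satisfy
\begin{equation}\label{bad}
\mbox{either}\quad\gamma_n=0,\ k_n\geq0,\qquad\mbox{or}\quad k_n=1,\ \gamma_n\to0.
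\end{equation}
Write $\delta_n=t_nf_n+\zeta_n$ as in (\ref{split}). If $\gamma_n=k_n=0$, we can subtract a multiple of $f_n$ from $\delta_n$ and assume that $0<t_n\leq1$. By (\ref{zeta}), in all cases $t_n$ and $\zeta_n$ are bounded and $\zeta_n^+\to0$. The integers $e\cdot\delta_n=4t_n+e\cdot\zeta_n$ are then bounded too. Passing to a subsequence, we may assume that
\begin{equation*}
e\cdot\delta_n=m,\qquad\zeta_n\to\zeta\in H^-.
\end{equation*}
Set $p_n=e\cdot\zeta_n=m-4t_n$. By (\ref{fn}),
\begin{equation}\label{kn}
-k_n=f_n\cdot\zeta_n=p_nj_n+\lambda_n\cdot\zeta_n+O(1).
\end{equation}
After passing to a further subsequence, one of the following three cases occurs.

\vspace{.1in}

\noindent \emph{Case 1: $k_n=k$ is constant.} From (\ref{kn}) and $j_n=-\lambda_n^2/8$ we get
\begin{equation*}
p_n\lambda_n\to8\,\frac{\lambda_*\cdot\zeta}{\lambda_*^2}\,\lambda_*.
\end{equation*}
The class $x_n=4\delta_n-mf_n=4\zeta_n-p_nf_n$ lies in $\Lambda\cap e^\perp$, and
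\begin{equation*}
(x_n)_N=4(\zeta_n)_N-p_n\lambda_n\to4\,s_{\lambda_*}(\zeta_N).
\end{equation*}
Since $\Lambda_N$ is discrete, $(x_n)_N$ is eventually equal to its limit $x\in\Lambda_N$. Then $s_{\lambda_*}(x)=4\zeta_N\in N^-$, and (G1) gives $x=0$. So $4\delta_n=mf_n+y_ne$ for some $y_n\in\R$. Multiplying by $f_n$ gives $y_n=-k$, and squaring gives $mk=4$. Thus $k\in\{1,2,4\}$, and $\delta_n$ is respectively
\begin{equation*}
f_n-\tfrac14e,\qquad\tfrac12(f_n-e),\qquad\tfrac14f_n-e.
\end{equation*}
The first and last classes are not integral, because $e$ and $f_n$ are primitive. The second is $\delta_{\xi_n}$, which has $k=2$ and $\gamma>0$ by (\ref{small}). This contradicts (\ref{bad}).

\vspace{.1in}

\noindent In the other two cases $k_n\to\infty$. Then $\gamma_n=0$, and (\ref{zeta}) gives $\zeta_n\in H^-$ and $t_nk_n\leq1$. In particular $t_n\to0$ and $p_n\to m$.

\vspace{.1in}

\noindent \emph{Case 2: $k_n\to\infty$ and $m\neq0$.} By (\ref{kn}), $k_n\geq j_n/2$ for large $n$. So $t_nj_n$ is bounded, and hence so is $\delta_n$. Along a subsequence $\delta_n$ is constant. Since $\gamma_n=0$, the direction of $f_n^+$ is then constant as well. But this direction converges to that of $e^+$ without being equal to it, a contradiction.

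\vspace{.1in}

\noindent \emph{Case 3: $k_n\to\infty$ and $m=0$.} Now $p_n=-4t_n$, and (\ref{kn}) gives
\begin{equation*}
1\geq t_nk_n=4t_n^2j_n+O(t_n|\lambda_n|).
\end{equation*}
So $t_n|\lambda_n|$ is bounded. The vectors $(\delta_n)_N=t_n\lambda_n+(\zeta_n)_N$ are therefore bounded, and they lie in $\Lambda_N$ because $m=0$. Along a subsequence they equal a fixed $x\in\Lambda_N$. Then $x^+=t_n\lambda_n^+\neq0$ for all these $n$, so $x^+$ is a nonzero multiple of $\lambda_*^+$. This contradicts (G2).
\hfill Q.E.D.

\end{appendix}

\end{document}
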